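# Cubulating median spaces: possible in rank two, impossible in rank three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a torsion-free group that acts properly and cocompactly on a geodesic median space of rank 3, but not on any CAT(0) cube complex, even after passing to a finite-index subgroup. This answers a question of Chatterji and Druţu in the negative. The rank is optimal: every finitely presented group acting properly on a geodesic median space of rank at most 2 acts properly and cocompactly on a CAT(0) cube complex of dimension at most 2.

## 1. Introduction

In a metric space, let $I(x,y)=\{p: d(x,p)+d(p,y)=d(x,y)\}$. The space is *median* if $I(x,y)\cap I(y,z)\cap I(z,x)$ is always a single point $m(x,y,z)$. A subset is *convex* if it contains the interval between any two of its points. A *halfspace* is a nonempty convex set with nonempty convex complement. Two halfspaces are *transverse* if they cut the space into four nonempty pieces. The *rank* is the largest size of a pairwise transverse family.

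A CAT(0) cube complex with its $\ell^1$ metric is median, and its rank is its dimension. Finite-rank median spaces generalise cube complexes as $\mathbb R$-trees generalise simplicial trees. Throughout, *proper* actions are metrically proper, and *geometric* means proper and cocompact.

Beyrer and Fioravanti [BF] encode cubulations of hyperbolic groups by integer-valued cross ratios, and ask when a real-valued cross ratio can be discretised. For arbitrary groups, the basic discretisation problem is the following analogue of Rips' theorem.

**Question** (Chatterji–Druţu [CD, §1.b]; see [Me, §1]). Does every group that acts geometrically on a finite-rank median space act geometrically on a CAT(0) cube complex?

**Previous results.** Chatterji and Druţu [CD] showed that irreducible uniform lattices in products of real hyperbolic spaces, which are not cubulable, act properly and coboundedly on median spaces of *infinite* rank. By Fioravanti's superrigidity theorem [F2], this cannot be done in finite rank. Minasyan [Mi] constructed a group with an unbounded, non-proper action on an $\mathbb R$-tree that fixes a point in every finite-dimensional CAT(0) cube complex (see [F1, §1]).

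On the positive side, rank 1 is classical. Casals-Ruiz and Kazachkov [CK] proved a Rips-type theorem for certain co-special actions, and Messaci [Me] proved discreteness of orbits under minimality hypotheses. The standard obstructions to cubulation extend to finite-rank median spaces [F1, F2, F3]. As [Me] records, no finite-rank counterexample was known.

**Theorem A.** There is a finitely presented torsion-free group $G$ that acts geometrically on a proper geodesic median space of rank 3 and does not act geometrically on any CAT(0) cube complex. Moreover, $G$ has no proper subgroup of finite index.

**Theorem B.** A finitely presented group that acts properly on a geodesic median space of rank at most 2 acts geometrically on a CAT(0) cube complex of dimension at most 2.

A complete connected median space of finite rank is geodesic and has a canonical bi-Lipschitz CAT(0) metric [Bo]. A group acting geometrically on it is therefore finitely presented. So for connected spaces the answer to the Question is yes in rank at most 2 and no in rank 3.

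Our group contains $\mathbb Z^2$, and we do not settle the Question for hyperbolic groups in rank at least 3. Nor do we rule out proper, non-cocompact cubical actions.

**Idea.** The usual way to discretise is to replace a real solution of a system of linear matching equations by a rational one. This works in rank 2. In rank 3, two different families of walls can cross a flat with the same slope, and cocompactness can force the slopes to agree in every cubulation. Equality of slopes is a *quadratic* equation in the weights, and we arrange for it to be $\lambda^2+\lambda=1$. The main work is to force the hyperplanes of an arbitrary cubulation to obey our matching equations (Proposition 4.1).

## 2. Gluing median spaces

Products carry the $\ell^1$ metric. We use the following standard facts [CDH, R].

- Finitely many pairwise intersecting convex sets have a common point (Helly).
- Disjoint nonempty convex subsets of a median algebra are separated by a halfspace.
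- A nonempty closed convex subset $Z$ of a complete median space has a *gate map* $\pi$, with $\pi x\in I(x,z)$ for all $z\in Z$.

An *arc* will mean an interval $I(x,y)$ isometric to a real interval. In particular, arcs are convex.

**Lemma 2.1.** Let complete geodesic median spaces $X_v$ of rank at most $r$, indexed by the vertices of a tree, be glued isometrically along nonempty closed convex subsets $Z_e$ indexed by its edges.

1. The result is a geodesic median space of rank at most $r$.
2. Suppose convex sets $C_v\subset X_v$ are given over a subtree, with $C_v\cap Z_e=C_{v'}\cap Z_e\ne\emptyset$ for each edge $e=vv'$ of that subtree. Then $\bigcup C_v$ is convex.

*Proof.* Each assertion involves finitely many points at a time, so by induction it suffices to treat $X_1\cup_ZX_2$. For $x\in X_1$ and $y\in X_2$,
$$d(x,y)=d(x,\pi x)+d(\pi x,\pi y)+d(\pi y,y).$$
Hence the union is geodesic, each $X_i$ is convex, and $I(x,y)=I(x,\pi y)\cup I(\pi x,y)$. The unique median of $x,x'\in X_1$ and $y\in X_2$ is $m(x,x',\pi y)$.

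A halfspace that does not cut $X_1$ is not transverse to one that does not cut $X_2$. So all members of a pairwise transverse family cut the same $X_i$, and by Helly they are transverse there. This proves (1).

For (2), if $x\in C_1$ and $y\in C_2$, then $\pi x$ and $\pi y$ lie in $C_1\cap Z=C_2\cap Z$. Now use the formula for $I(x,y)$. ∎

Call a pair $(G,X)$ *admissible* if:

- $X$ is a proper geodesic median space of rank at most 3;
- any two points of $X$ are joined by a finite concatenation of arcs;
- $G$ is torsion-free and acts geometrically on $X$.

Consider an amalgam or HNN extension whose vertex groups belong to admissible pairs. Suppose the two copies of the edge group act cocompactly on equivariantly isometric closed convex subsets $Z$ of rank at most 2. Form the tree of spaces over the Bass–Serre tree, with a *collar* $Z\times[0,1]$ for each edge. The collars attached to each vertex space form a locally finite family. So this space is proper and the action is geometric, and by Lemma 2.1 the new pair is admissible.

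An *enlargement* of $(G,X)$ is a pair obtained by finitely many such steps. It contains $G$ as a subgroup and $X$ as a convex subset.

Fix an infinite simple torsion-free group $Q$ acting geometrically on a product $T_1\times T_2$ of regular trees and preserving the factors [BM2]. The stabiliser of a vertex of $T_2$ acts cocompactly on $T_1$. It therefore contains an element $q$ that translates along a convex line. By rescaling, we can give $q$ any positive translation length.

## 3. Constraining halfspaces

Let a group act on a CAT(0) cube complex $\mathcal K$. Halfspaces of $\mathcal K$ will be the usual combinatorial ones. For a vertex $x$ put
$$\mathrm{Sk}(g)=\{H : g^nx\in H\text{ and }g^{-n}x\notin H\text{ for all large }n\}.$$

If no nontrivial power of $g$ fixes $H$, and $P$ is a finite set of vertices, then $H$ cuts only finitely many of the sets $g^nP$. It follows that $\mathrm{Sk}(g)$ does not depend on $x$, and that
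$$\mathrm{Sk}(g^n)=\mathrm{Sk}(g)\ \ (n>0),\qquad \mathrm{Sk}(rgr^{-1})=r\,\mathrm{Sk}(g),\qquad \mathrm{Sk}(g)\cap\mathrm{Sk}(g^{-1})=\emptyset .$$
The group $\langle g\rangle$ acts freely on $\mathrm{Sk}(g)$. There are finitely many orbits, since each contains a halfspace separating $x$ from $gx$.

If $\mathrm{Sk}(g)=\emptyset$, then $g$ fixes a point [Ha]. If $\mathcal K$ is finite-dimensional and every element of a finitely generated group fixes a point, then the whole group fixes a point, and hence preserves a cube ([S, Theorem 5.1]; see [LV]).

**Lemma 3.1.** A copy of $Q$ that commutes with $g$ fixes every element of $\mathrm{Sk}(g)$.

*Proof.* It acts on $\mathrm{Sk}(g)$ through a group $\mathbb Z\wr\mathrm{Sym}(m)$, which is residually finite. ∎

We say that a group *forces* a statement if the statement holds for all its actions on finite-dimensional CAT(0) cube complexes. Every overgroup then forces it too.

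**Lemma 3.2.** Let $(G,X)$ be admissible.

(a) Suppose $w,t\in G$ commute and preserve a convex $\ell^1$-plane, translating along its two coordinate directions. Then some enlargement forces $t$ to fix every element of $\mathrm{Sk}(w)$.

(b) Suppose $\langle w,w'\rangle$ acts freely on a convex tree $Y$, with quotient a figure eight or a dumbbell whose loops represent $w$ and $w'$. Then some enlargement forces $\mathrm{Sk}(w)\cap\mathrm{Sk}(w')=\emptyset$.

*Proof.* (a) Amalgamate along the plane with $\langle w\rangle\times Q$, acting on $\mathbb R\times T_1\times T_2$, so that $t=q$. Apply Lemma 3.1.

(b) Reversing the second loop lifts to an isometry $\iota$ of $Y$. It fixes the axis of $w$ pointwise and conjugates $(w,w')$ to $(w,w'^{-1})$. Form the corresponding HNN extension. Its stable letter $t$ acts on a convex copy of $Y\times\mathbb R$ by $\iota$ times a translation, so we can apply (a) to $w$ and $t$. If $H\in\mathrm{Sk}(w)\cap\mathrm{Sk}(w')$, then $H=tH\in\mathrm{Sk}(w'^{-1})$, which is impossible. ∎

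## 4. Rigid trees

Let $\Gamma$ be a finite metric graph without loops, with two or three vertices, any two of which are adjacent. If $\Gamma$ has two vertices and at least three edges, we allow two edges $h,k$ to be *marked*.

Let $Y$ be a tree with a map to $\Gamma$ that sends edges isometrically to edges. The *type* of an edge of $Y$ is its image. Form $\Theta(Y)$ from $Y$ as follows: whenever edges of types $h$ and $k$ share a vertex, attach the $\ell^1$ right triangle that has them as its axis-parallel legs. If nothing is marked, $\Theta(Y)=Y$.

**Proposition 4.1.** Let $(G,X)$ be admissible. Suppose a subgroup $F_0\cong\pi_1\Gamma$ acts in the natural way on a convex copy of $\Theta(\widetilde\Gamma)$ in $X$. Then there is an enlargement with the following property.

For each proper action of it on a finite-dimensional CAT(0) cube complex, there are pairwise disjoint nonempty sets of halfspaces $\mathcal H(f)$, indexed $F_0$-equivariantly by the oriented edges of $\widetilde\Gamma$, such that:

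1. If $H\in\mathcal H(f)$ and $1\ne g\in F_0$, then $H\in\mathrm{Sk}(g)$ if and only if the oriented axis of $g$ contains $f$.
2. If the axis of $g$ covers an embedded cycle of $\Gamma$ other than $h\cup k$, then every $H\in\mathrm{Sk}(g)$ lies in some $\mathcal H(f)$.

The proof occupies this section. The use of HNN extensions by commensurations follows Leary–Minasyan [LM] and Hughes [Hu]. Lemma 4.2 adapts arguments of Leighton and Bass–Kulkarni [BK], and of Burger–Mozes [BM1, §3.3].

### 4.1. A dense group of commensurations

Replace each edge of $\Gamma$ by six parallel copies labelled $1,\dots,6$, obtaining $\Gamma_6$. Let $T$ be its universal cover and $F=\pi_1\Gamma_6$. The edges labelled 1 give inclusions $\widetilde\Gamma\subset T$ and $F_0\le F$. The six edges of one type at a vertex of $T$ form a *bundle*.

Let $U$ be the group of automorphisms of $T$ that commute with the map to $\Gamma$ and induce an even permutation of labels on every bundle. Give $U$ the topology of pointwise convergence. It contains $F$ and is transitive on the edges of each type. Any compatible choice of even local permutations on a subtree extends outwards to an element of $U$.

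**Lemma 4.2.** There are finitely many elements of $U$ that commensurate $F$ and, together with $F$, generate a dense subgroup.

*Proof.* For a finite subtree $D$, let $D^+$ be $D$ together with all incident edges.

*Commensurations are dense.* Fix $g\in U$ and $D$. Over each vertex of $\Gamma$ take $N$ vertices. Decorate each by a tuple of even permutations $(\pi_e)$, one for each incident edge $e$ of $\Gamma$, with all tuples occurring equally often. Give each such vertex half-edges labelled $(e,i,\pi_e(i))$ for $1\le i\le 6$. Each label $(e,i,j)$ then occurs $N/6$ times over each end of $e$.

For large $N$ we can select distinct vertices carrying the local permutations of $g$ on $D$, and join them as in $D$. Pair the remaining half-edges over opposite ends, respecting labels. Forgetting $j$, or forgetting $i$, gives two coverings from this finite graph to $\Gamma_6$. Comparing them gives an element of $U$ that commensurates $F$ and agrees with $g$ on $D^+$.

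*Finitely many suffice.* For a subgroup $R$ with $F\le R\le U$, let $P(n)$ be the following statement: whenever $D$ has combinatorial diameter at most $n$, every element of $U$ agrees on $D^+$ with an element of $R$. Modulo $F$, the statement $P(2)$ consists of finitely many conditions, so finitely many commensurations achieve it. We show that $P(n-1)$ implies $P(n)$ for $n\ge3$.

We may assume $D$ is a ball of diameter $n$ about a vertex or the midpoint of an edge. Let $D^\circ$ be $D$ without its leaves, so that $(D^\circ)^+=D$. Let $K$ be the pointwise stabiliser of $D$ in $R$. For a leaf $u$, let $\Pi_u$ be the group of allowed permutations of the edges at $u$ that fix the inward edge. It is a product of copies of $A_5$ and $A_6$. By $P(n-1)$ for $D^\circ$, it suffices to show that $K\to\prod_u\Pi_u$ is onto.

A subgroup of a finite product of nonabelian simple groups is the whole product if it surjects onto every pair of factors. If $d(u,u')<n$, then $D^\circ\cup\{u,u'\}$ has diameter less than $n$. So $K$ surjects onto each $\Pi_u$, and onto $\Pi_u\times\Pi_{u'}$ for distinct such leaves.

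Now let $d(u,u')=n$. Suppose $K$ does not surject onto $A\times A'$, for simple factors $A\le\Pi_u$ and $A'\le\Pi_{u'}$. By Goursat's lemma, $K\to A$ and $K\to A'$ have the same kernel. By $P(n-1)$ for $D^\circ\cup\{u\}$, some $s\in R$ fixes $D^\circ$ and all edges at $u$, and moves $u'$ to a leaf $u''$ at distance 2 from $u'$. This element normalises $K$. Conjugating by it shows that $K\to A'$ has the same kernel as the map to a simple factor of $\Pi_{u''}$. This contradicts surjectivity onto $\Pi_{u'}\times\Pi_{u''}$. ∎

### 4.2. The enlargement

We first check that $\Theta(T)$ is a geodesic median space of rank at most 2. In the marked case, the triangles at a vertex $v$ form the set
$$D_v=\{(s,t)\in Y_h\times Y_k:\ d(s,v)/|h|+d(t,v)/|k|\le1\},$$
where $Y_h,Y_k$ are the stars formed by the two marked bundles at $v$. This set is geodesic. It is closed under medians, being an intersection of sets that are each a union of two convex sets.

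The space $\Theta(T)$ is a tree of spaces made from the $D_v$ and the unmarked edges, glued along marked edges and points. So Lemma 2.1 applies. It also shows that $\Theta(Y)$ is convex for every subtree $Y\subset T$. The group $U$ acts on $\Theta(T)$ by isometries.

Let $W\subset F$ consist of the elements that go once around an embedded cycle of $\Gamma_6$ not made of an $h$-edge and a $k$-edge. This is a finite union of conjugacy classes, and the axes of its elements are convex in $\Theta(T)$.

Let $w\in W$. Consider an automorphism of $\Gamma_6$ that fixes the vertices, permutes each set of six parallel edges evenly, and fixes the edges of the cycle of $w$. It has a lift in $U$ that fixes the axis of $w$ pointwise, normalises $F$ and commutes with $w$. Call these lifts the *symmetries of $w$*. At any vertex of the axis, they induce every permutation that is even on each bundle and fixes the two edges of the axis.

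Let $R$ be the multiple HNN extension of $F$ with:

- a stable letter for each commensuration in Lemma 4.2;
- a stable letter for each symmetry of each conjugacy representative in $W$.

Each letter induces the corresponding isomorphism between finite-index subgroups of $F$. For a symmetry we use all of $F$.

Thus $R$ acts on $T$ through a dense subgroup of $U$. It also acts on its Bass–Serre tree $T'$, which is locally finite. The vertex stabilisers in $T'$ are the conjugates of $F$, so $(R,\Theta(T)\times T')$ is admissible. We identify $\Theta(T)$ with the slice preserved by $F$.

Amalgamate $G$ and $R$ over $F_0$, along $\Theta(\widetilde\Gamma)$. We enlarge further to force three properties for all $w\in W$. Up to conjugacy, each needs finitely many steps.

**(E1)** *Each symmetry of $w$ is induced by an element of $R$ that fixes every member of $\mathrm{Sk}(w)$.*

Apply Lemma 3.2(a) to $w$ and the stable letter of the symmetry, using the product of their axes in $T$ and $T'$.

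**(E2)** *For each vertex $v$ on the axis of $w$ there is $w'\in W$ with $\mathrm{Sk}(w)\cap\mathrm{Sk}(w')=\emptyset$, such that the two axes meet only in $v$, and some element of $U_v$ conjugates $w$ to $w'$.*

Choose even permutations of the parallel edges that move every edge of the cycle of $w$ off that cycle. Conjugate $w$ by the lift fixing $v$ to obtain $w'$. The resulting figure eight immerses in $\Gamma_6$ and does not contain both marked types. Its universal cover is therefore a convex tree, and Lemma 3.2(b) applies.

**(E3)** *If $g\in R$ fixes a vertex of $T$, then $\mathrm{Sk}(w)\cap\mathrm{Sk}(g)=\emptyset$.*

Choose $v$ on the axis of $w$. Its stabiliser $R_v$ acts geometrically on $\{v\}\times T'$. Amalgamate along this tree with $R_v\times Q$, acting on $T'\times T_1\times T_2$. Use the slice $T'\times\{x_0\}$, with $x_0$ on the axis of $q$.

The axes of $w$ and $qwq^{-1}$ are then joined by a path made of two collar arcs and a copy of $[x_0,qx_0]$. No nontrivial power of $w$ lies in $R_v$. So by Lemma 2.1(2), the translates of the two axes and this path under $\langle w,qwq^{-1}\rangle$ form a convex tree with quotient a dumbbell. Use Lemma 3.2(b) to force $\mathrm{Sk}(w)\cap\mathrm{Sk}(qwq^{-1})=\emptyset$.

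Suppose now that $H\in\mathrm{Sk}(w)\cap\mathrm{Sk}(g)$. A positive power of $g$ lies in $R_v$, so $qH=H$ by Lemma 3.1. Then $H\in\mathrm{Sk}(qwq^{-1})$, a contradiction.

### 4.3. Proof of Proposition 4.1

Let the enlargement act properly on a finite-dimensional CAT(0) cube complex. Fix $w\in W$ and $H\in\mathrm{Sk}(w)$. We show that $H$ behaves like a single edge of $T$.

**Step 1: a colouring of $T$.** Pass to the restriction quotient [CS] that retains only the $R$-orbit of the hyperplane of $H$. By (E3), $\mathrm{Sk}(g)$ is empty in this quotient whenever $g\in R$ fixes a vertex of $T$. Each $R_v$ is finitely generated, so it preserves a cube $C_v$. Choose these cubes equivariantly.

Put $c(v)=1$ if $H$ contains every vertex of $C_v$, and $c(v)=0$ otherwise. By the observations at the start of §3, for $1\neq g\in F$:

> (∗) $H\in\mathrm{Sk}(g)$ if and only if, along the axis of $g$, the colouring $c$ is eventually 1 in the forward direction and eventually 0 in the backward direction.

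A colouring *cuts* an edge if it differs at the endpoints. Only finitely many colourings in the orbit $Rc$ cut a given edge $vv'$, because only finitely many halfspaces cut $C_v\cup C_{v'}$.

The orbit $Rc$ is $U$-invariant. Indeed, let $r_n\in R$ converge to $g\in U$, and let $c$ cut $f$. Then $r_nc\to gc$, and $r_nc$ cuts $gf$ for all large $n$. So the sequence takes finitely many values, and $gc\in Rc$.

Choose $\rho$ so that distinct members of $Rc$ that cut the same edge differ on its $\rho$-neighbourhood. Then $c$ is preserved by every element of $U$ that fixes pointwise the $\rho$-neighbourhood of some edge cut by $c$.

**Step 2: $c$ cuts finitely many edges.** Call a component of $T\setminus\{v\}$ *long* if it contains the $\rho$-neighbourhood of a cut edge. The pointwise stabiliser in $U$ of a long component preserves $c$.

The pointwise stabilisers of two different components generate $U_v$. Indeed, they generate all allowed permutations at $v$, and every element supported in a single component lies in one of them.

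So if a vertex $v$ on the axis of $w$ had two long components, $U_v$ would preserve $c$. By (∗), this contradicts (E2). Hence there is at most one long component at each vertex of the axis.

By (E1), the symmetries of $w$ preserve $c$. They move every component that misses the axis, so no such component is long. Thus all cut edges lie within $\rho$ of the axis. If there were infinitely many, a vertex of the axis between two distant ones would have two long components.

By (∗), $c$ therefore extends to a nonconstant, locally constant function on $\partial T$.

**Step 3: this function is the indicator of the ends beyond one edge.** Call an edge at a vertex $v$ *pure* if $c$ is constant on the ends beyond it. That constant is its *value*. Walk along impure edges without backtracking for as long as possible. By Step 2 we stop, at a vertex $v$ where at most one edge is impure and both values occur among the pure edges.

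Call two pure edges at $v$ with different values a *good pair*, unless their types are $h$ and $k$. Good pairs exist, because some pure edge has unmarked type. By our hypotheses on $\Gamma$, any good pair lies on the axis of some $w_1\in W$. By (∗), we may orient this axis so that $H\in\mathrm{Sk}(w_1)$.

The symmetries of $w_1$ preserve $c$. They would move an impure edge to a second one, so all edges at $v$ are pure. They also give:

> (†) After deleting any good pair, the remaining edges of each bundle at $v$ have a common value.

Fix a good pair $f,f'$. Suppose each of them had the same value as the remaining edges of its bundle. Then (∗) would contradict (E2) for $w_1$. So one of them, say $f'$, differs in value from all other edges of its bundle. By (†), every good pair contains $f'$.

Suppose another edge $f''$ has the same value as $f'$. It cannot form a good pair with another edge of the bundle of $f'$, so the types of $f'$ and $f''$ are $h$ and $k$. In particular, all unmarked edges have the opposite value. But then $f''$ forms a good pair with one of them, a contradiction. So $f'$ is the only edge with its value, as required.

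**Step 4: conclusion.** For an oriented edge $f$ of $T$, let $\mathcal H(f)$ be the set of halfspaces $H$ with the following property: for every $1\ne g\in F$, we have $H\in\mathrm{Sk}(g)$ exactly when the oriented axis of $g$ contains $f$.

These sets are disjoint, since axes distinguish oriented edges. They are $R$-equivariant, since $R$ commensurates $F$. Assertion (1) holds by definition, and (2) follows from Step 3 and (∗).

Finally, let $w$ go around two parallel edges of the same type $e$. Properness gives $\mathrm{Sk}(w)\ne\emptyset$, so $\mathcal H(f)\neq\emptyset$ for some $f$ of type $e$. The group $R$ is transitive on edges of type $e$, and complementation reverses orientation. So every $\mathcal H(f)$ is nonempty. ∎

## 5. Proof of Theorem A

Let $\theta=(\sqrt5-1)/2$, so that $\theta+\theta^2=1$. Put
$$S=\{(s,t)\in\mathbb R^2:0\le s-t\le1\},\qquad\Sigma=S\times\mathbb R,$$
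with coordinates $(s,t,u)$ and metric $|ds|+\theta|dt|+|du|$. The set $\Sigma$ is a linearly convex sublattice of $\mathbb R^3$, so it is a geodesic median space of rank 3. The translations
$$z=(1,1,0),\qquad a=(\theta,\theta,1)$$
make $(\mathbb Z^2,\Sigma)$ admissible. We enlarge this pair in five steps. All statements about halfspaces refer to an arbitrary proper action of the final group on a finite-dimensional CAT(0) cube complex.

### 5.1. The construction

**Step 1: handles.** Consider the following six boxes in $\Sigma$, each with a chosen direction.

| Name | Box | Direction | Length in that direction |
|---|---|---|---|
| $E_h$ | $[0,1]\times\{0\}\times\{0\}$ | $s$ | $1$ |
| $A_h$ | $[0,\theta]\times[\theta-1,0]\times[0,1]$ | $s$ | $\theta$ |
| $B_h$ | $[\theta,1]\times[0,\theta]\times[0,1]$ | $s$ | $\theta^2$ |
| $E_k$ | $\{1\}\times[0,1]\times\{0\}$ | $t$ | $\theta$ |
| $A_k$ | $[\theta,1]\times[0,\theta]\times[0,1]$ | $t$ | $\theta^2$ |
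| $B_k$ | $[1,1+\theta]\times[\theta,1]\times[0,1]$ | $t$ | $\theta^3$ |

For $j\in\{h,k\}$, the arc $E_j$ is the concatenation of an arc across $A_j$ and an arc across $B_j$. The arc $aE_j$ is the concatenation of an arc across $B_j$ and an arc across $zA_j$.

Each box $P$ has an initial face $P^-$ and a terminal face $P^+$, identified by translation in the chosen direction. For each $P$, make two HNN extensions over the trivial group, with stable letters $x_P,y_P$. Their collars join $P^+$ to $x_PP^-$ and to $y_PP^-$ respectively. For $g\in\mathbb Z^2$ put $x_{gP}=gx_Pg^{-1}$ and $y_{gP}=gy_Pg^{-1}$. Define
$$[P]=\mathrm{Sk}(x_P)\cap\mathrm{Sk}(y_P),\qquad\text{so that }[gP]=g[P].$$

**Step 2: matching equations.** Let $J$ be one of the four arcs $E_j$ and $aE_j$. Associate to it the three boxes $E_j,A_j,B_j$ in the first case, and $aE_j,B_j,zA_j$ in the second.

The six corresponding letters generate a free group. The translates under this group of $J$, together with the collar arcs that join them, form a tree. This tree is convex by Lemma 2.1(2), because $J$ meets each relevant face in one point. Its quotient has three pairwise adjacent vertices. It consists of $J$, divided into two edges, and six handles.

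Apply Proposition 4.1 to each of these four trees. For each of the three boxes $P$, the axes of $x_P$ and $y_P$ cover embedded cycles and overlap exactly in $J\cap P$. So $[P]$ is the union of the sets $\mathcal H(f)$ over the positively oriented edges of $J\cap P$. Hence
$$[E_j]=[A_j]\sqcup[B_j],\qquad a[E_j]=[B_j]\sqcup z[A_j]\qquad(j=h,k).\tag{1}$$

Next, the $\langle z\rangle$-translates of $E_h\cup E_k$ form a staircase. Filling its corners with triangles gives exactly $S\times\{0\}$. Consider the free group generated by $z$ and the four letters of $E_h$ and $E_k$. The translates of $S\times\{0\}$ under this group, together with the collar arcs joining them, form a convex copy of $\Theta(\widetilde\Gamma)$. Here $\Gamma$ has two vertices, marked edges $h=E_h$ and $k=E_k$, and four handles.

Apply Proposition 4.1 once more. As before, $[E_j]=\mathcal H(E_j)$. So
$$\emptyset\ne[E_j]\subset\mathrm{Sk}(z),\quad\text{and the sets }z^n[E_j]\ (n\in\mathbb Z)\text{ are pairwise disjoint.}\tag{2}$$
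Since $\mathrm{Sk}(z)$ has finitely many $\langle z\rangle$-orbits, $[E_j]$ is finite.

**Step 3: linking the two families.** Each group $\langle x_P,y_P\rangle$ acts on a convex tree whose quotient consists of an arc across $P$ and two handles of length 1. The boxes $A_h$ and $E_k$ have the same length, as do $B_h$ and $A_k$. So we may add stable letters conjugating the corresponding pairs $(x_P,y_P)$. This gives
$$\#[A_h]=\#[E_k],\qquad\#[B_h]=\#[A_k].\tag{3}$$

**Step 4: two more flats.** Amalgamate over $\langle z\rangle$, along $S\times\{0\}$, with $\langle z\rangle\times F(b_1,b_2)$ acting on the product of $S$ and a tree. Put $Z_i=\langle z,b_i\rangle\cong\mathbb Z^2$.

**Step 5: removing finite quotients.** Choose a finite generating set for the group constructed so far, and a base point $p$. For each generator $g$, choose points $p=p_0,\dots,p_m=gp$ such that each $I(p_i,p_{i+1})$ is an arc. Add free letters $y_0,\dots,y_{m-1}$, where the collar of $y_i$ is an edge from $p_{i+1}$ to $y_ip_i$.

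By Lemma 2.1(2), each $y_i$ translates along a convex line. So does $y_{m-1}\cdots y_0g^{-1}$, whose axis consists entirely of new edges. Amalgamate each of these elements with $q$ in a new copy of $Q$.

Call the resulting admissible pair $(G,X)$. In any finite quotient of $G$, the copies of $Q$ die. Hence so do all the $y_i$ and all the generators $g$. So $G$ has no proper finite-index subgroup. It is finitely presented, being built from finitely presented groups along finitely generated edge groups. The space $X$ contains $\Sigma$ and so has rank exactly 3.

### 5.2. The obstruction

Suppose $G$ acts geometrically on a CAT(0) cube complex $\mathcal K$. Then $\mathcal K$ is locally finite and finite-dimensional, so (1)–(3) hold.

**Lemma 5.1.** If $H,K\in\mathrm{Sk}(z)$, then $H$ is transverse to $z^nK$ for only finitely many $n$.

*Proof.* All edge groups in Steps 4 and 5 are cyclic or trivial. So a finite-index subgroup of $Z_i$ fixes a unique vertex in each of the corresponding Bass–Serre trees. Its centraliser therefore lies in $\langle z\rangle\times F(b_1,b_2)$, and equals $Z_i$. Thus $Z_i$ is *highest*: none of its finite-index subgroups lies in a virtually abelian subgroup of higher rank.

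The cubical flat torus theorem [WW, Theorem 3.6] says that, in a geometric cubical action, a highest abelian subgroup acts cocompactly on a convex subcomplex. Let $Y_i$ be such a subcomplex for $Z_i$. After passing to cubical neighbourhoods, we may assume $Y=Y_1\cap Y_2$ is nonempty. By properness, $Z_1\cap Z_2=\langle z\rangle$ acts cocompactly on $Y$.

Every member of $\mathrm{Sk}(z)$ cuts $Y$. By Helly, two transverse members cross in a square of $Y$. There are finitely many $\langle z\rangle$-orbits of squares in $Y$, while the pairs $(H,z^nK)$ lie in distinct $\langle z\rangle$-orbits. ∎

By (1), the formula
$$\pi_j(H)=\begin{cases}a^{-1}zH,&H\in[A_j],\\ a^{-1}H,&H\in[B_j]\end{cases}$$
defines a permutation of the finite set $[E_j]$. Choose $m>0$ with $\pi_h^m$ and $\pi_k^m$ both trivial. For $H\in[E_j]$, let $p(H)$ be the number of $i\in\{0,\dots,m-1\}$ with $\pi_j^iH\in[A_j]$. Since $a$ and $z$ commute,
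$$a^mH=z^{p(H)}H,\qquad\sum_{H\in[E_j]}p(H)=m\,\#[A_j].\tag{4}$$

We claim that $p$ is constant on $[E_h]\cup[E_k]$. Suppose $p(K)-p(H)=d\neq0$. Then $g=a^mz^{-p(H)}$ fixes $H$ and sends $K$ to $z^dK$.

Fix $n$ and a vertex $x$. All the vertices $g^ix$ lie on the same side of $H$. On the other hand, $g^ix\in z^nK$ if and only if $z^{id-n}x\in K$. Since $K\in\mathrm{Sk}(z)$, this holds for some $i$ and fails for others. Taking $x$ on either side of $H$ shows that $H$ is transverse to $z^nK$ for every $n$. This contradicts Lemma 5.1 and proves the claim.

By (4), there is a single rational number $\lambda$ with $\#[A_j]=\lambda\,\#[E_j]$ for both $j$. Now (1) and (3) give
$$(1-\lambda)\,\#[E_h]=\#[B_h]=\#[A_k]=\lambda\,\#[E_k]=\lambda\,\#[A_h]=\lambda^2\,\#[E_h].$$
By (2), $\#[E_h]>0$. So $\lambda^2+\lambda=1$, which has no rational solution. This proves Theorem A. ∎

## 6. Proof of Theorem B

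Let $G$ be finitely presented and act properly on a geodesic median space $X$ of rank at most 2. We use two more standard facts [R, Bo].

- A finite subset of $X$ generates a finite median subalgebra $M$. This is the vertex set of a CAT(0) cube complex $|M|$ of dimension at most 2.
- If $p_{00},p_{10},p_{11},p_{01}$ is a square of $|M|$, then $I(p_{00},p_{11})$ is isometric to $I(p_{00},p_{10})\times I(p_{00},p_{01})$.

In particular, parallel edges of $|M|$ span isometric intervals. Since $X$ has rank at most 2, both factors above have rank 1, so they are arcs. We call a convex product of two nondegenerate arcs a *rectangle*.

**Step 1: we may assume $G$ is one-ended.** By Dunwoody's theorem [D], $G$ is the fundamental group of a finite graph of groups with finite edge groups. The vertex groups are finitely presented, and each is finite or one-ended. Suppose the theorem holds for them. After subdividing their complexes, each edge group fixes a vertex. Joining these vertices by edges, in the pattern of the Bass–Serre tree, gives the required complex for $G$.

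**Step 2: some orbit is connected by arcs.** Write $x\sim y$ if $x$ and $y$ are joined by a finite concatenation of arcs. Each map $m(\cdot,b,c)$ is a median morphism that sends intervals onto intervals, so it sends arcs to arcs. Hence $X/{\sim}$ is a median algebra. Inequivalent points are therefore separated by a halfspace $H$ that is a union of classes.

The frontier of such an $H$ is a single point. Otherwise, choose $p',q'\in H$ and $p'',q''\notin H$, with $p',p''$ very close to one frontier point and $q',q''$ very close to another. The intervals $I(p',p'')$ and $I(q',q'')$ are disjoint, so some halfspace $K$ separates them. In the subalgebra generated by these four points, $H$ and $K$ cross in a square. A side of that square spans an arc cut by $H$, a contradiction.

Fix $x\in X$ and a Cayley graph of $G$. Every path from $H$ to its complement passes through the frontier point. By properness, the edges leaving $\{g:gx\in H\}$ form a set whose diameter is bounded independently of $H$. Since $G$ is one-ended, there is a constant $B$ such that, for every such $H$, either $\{g:gx\in H\}$ or its complement has diameter at most $B$.

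Choose $g_1,g_2,g_3$ pairwise more than $B$ apart, and put $x_0=m(g_1x,g_2x,g_3x)$. For every $g$, at least two of the points $gg_ix$ lie on the large side of $H$. Hence so does $gx_0$. So no such $H$ cuts $Gx_0$, and this orbit lies in one class.

**Step 3: filling loops.** Consider a loop made of finitely many arcs, and let $M$ be the subalgebra generated by their endpoints. Every hyperplane of $|M|$ separates two consecutive endpoints. So every edge of $|M|$ is parallel to an edge contained in one of the given arcs, and therefore spans an arc.

Thus $|M|$ maps to $X$, taking edges to arcs and squares to rectangles, and the loop factors through this map. Since $|M|$ is contractible, the loop is null-homotopic in a finite union of arcs and rectangles.

Together with Step 2, this gives an equivariant map from a Cayley 2-complex of $G$ to a connected subspace $Y\subset X$. Here $Y$ is a union of finitely many orbits of arcs and rectangles. By properness, this union is locally finite.

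**Step 4: making $Y$ a square complex.** By convexity, any two of these arcs or rectangles meet in a coordinate sub-box of each, if they meet at all. Let $Y^1$ be the union of the arcs and of the boundaries of all intersections $R\cap R'$ of the rectangles. We allow $R=R'$, and we include the whole intersection if it is degenerate.

Rectangles through a point outside $Y^1$ agree near that point. So each component of $Y\setminus Y^1$ lies in one rectangle, and its frontier consists of finitely many axis-parallel segments and points. Cut each component along the axis-parallel lines through the vertices of its frontier. We obtain a $G$-invariant, locally finite cell structure on $Y$. Its edges are arcs, and its 2-cells are rectangles with subdivided sides.

At a vertex $p$, consider the graph whose vertices are the germs of arcs in $Y$ issuing from $p$, and whose edges are the germs of quadrants in $Y$. This graph is simple, because a rectangle is the interval between the far ends of two adjacent sides. It has no triangle, since halfspaces cutting the three arcs close to $p$ would be pairwise transverse.

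Assign a variable to each orbit of edges. Requiring opposite sides of every 2-cell to have equal length gives a finite homogeneous linear system over $\mathbb Z$. The actual lengths are a positive real solution, so there is a positive integer solution. Use it to remetrise $Y$, and subdivide into unit edges and squares.

The links at the old vertices are the graphs just described. The links at the new vertices are suspensions of finite sets. So $Y$ becomes a nonpositively curved cube complex of dimension at most 2, on which $G$ acts properly and cocompactly.

**Step 5: passing to a simply connected complex.** The extension $\widetilde G$ of $G$ by $\pi_1Y$ acts geometrically on the CAT(0) complex $\widetilde Y$. The map from the Cayley complex lifts to $\widetilde Y$, and the lift determines a section $G\to\widetilde G$. So $G$ is a finitely presented subgroup of $\widetilde G$.

Hanlon and Martínez-Pedroza [HM, Theorem 1.1] proved the following. Let $\mathcal C$ be a class of complexes closed under full subcomplexes and covers. Then the class of groups acting properly and cocompactly on connected, simply connected members of $\mathcal C$ is closed under finitely presented subgroups.

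Nonpositively curved cube complexes of dimension at most 2 form such a class. Hence $G$ acts geometrically on a CAT(0) cube complex of dimension at most 2. ∎
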